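\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\K}{\mathscr K}
\newcommand{\Q}{\mathscr Q}
\newcommand{\G}{\mathscr G}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[The Calkin algebra determines Hilbert space]{The Calkin algebra determines Hilbert space among separable Banach spaces}
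\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 47L10, 46C15; Secondary 46B03, 46B28, 46L05}

\begin{abstract}
We prove that a separable Banach space $X$ is isomorphic to $\ell_2$ if the algebras $\B(X)/\K(X)$ and $\B(\ell_2)/\K(\ell_2)$ are isomorphic. No approximation property of $X$, regularity of the isomorphism or additional set-theoretic axiom is assumed.

More generally, the classical Calkin algebra is the only purely infinite, simple, countably degree-$1$ saturated $C^*$-algebra which is isomorphic to the Calkin algebra of a separable Banach space. This excludes all other simple coronas of simple $\sigma$-unital $C^*$-algebras, as well as the ultrapowers of the Cuntz algebras.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}
\noindent
The \emph{Calkin algebra} of a Banach space $X$ is the quotient $\Q(X)=\B(X)/\K(X)$ of the bounded operators on $X$ by the compact ones. Before the quotient is taken, the algebra remembers the space~\cite{ei}.

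\begin{theorem}[Eidelheit]
Banach spaces $X$ and $Y$ are isomorphic whenever the algebras $\B(X)$ and $\B(Y)$ are isomorphic.
\end{theorem}

The proof recovers $X$ from the operators of rank one, and these vanish in $\Q(X)$. In general the loss cannot be repaired: Argyros and Haydon~\cite{ah} constructed mutually non-isomorphic spaces whose Calkin algebras are all one-dimensional. Our main result is that Hilbert space can nevertheless be recognized from its Calkin algebra.

\begin{theorem}\label{main}
Let $X$ be a separable real or complex Banach space. Then $\Q(X)$ is isomorphic to $\Q(\ell_2)$ as an algebra if and only if $X$ is isomorphic to $\ell_2$.
\end{theorem}

The theorem cannot be proved by showing that the given isomorphism is induced by an operator. Indeed, under the Continuum Hypothesis $\Q(\ell_2)$ has more automorphisms than there are operators on $\ell_2$, by a theorem of Phillips and Weaver~\cite{pw}. Our proof uses only the following two properties of $\Q(\ell_2)$.

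\begin{definition}
Let $\A\ne\mathbb C$ be a non-zero unital $C^*$-algebra. It is \emph{purely infinite and simple} if $1\in\{bac:b,c\in\A\}$ for each non-zero $a\in\A$.

Consider countable families of conditions $\|P_n(x_1,x_2,\ldots)\|\in I_n$, where $P_n$ is a $*$-polynomial of degree one with coefficients in $\A$ and $I_n\subseteq\mathbb R$ is compact. Following Farah and Hart~\cite{fh}, we call $\A$ \emph{countably degree-$1$ saturated} if such a family has a solution in the unit ball whenever each finite subfamily has arbitrarily good approximate solutions there.
\end{definition}

The corona $M(B)/B$ of a $\sigma$-unital $C^*$-algebra $B$ is countably degree-$1$ saturated \cite[Theorem~1.4]{fh}. This applies in particular to $\Q(\ell_2)$.

\begin{theorem}\label{general}
Let $X$ be a separable complex Banach space such that $\Q(X)$ is isomorphic as an algebra to a purely infinite, simple, countably degree-$1$ saturated $C^*$-algebra. Then $X$ is isomorphic to $\ell_2$.
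\end{theorem}

Horv\'ath and Kania \cite[Problem~1.2]{hk} asked for classes of algebras which are not Calkin algebras of spaces of a given density. Theorem~\ref{general} supplies two in the separable case.

\begin{corollary}\label{cor}
The following algebras are not isomorphic to the Calkin algebra of any separable Banach space:
\begin{enumerate}
\item the simple coronas of simple, non-unital, $\sigma$-unital $C^*$-algebras, except those which are $*$-isomorphic to $\Q(\ell_2)$;
\item the ultrapowers, along free ultrafilters on $\N$, of unital, purely infinite, simple $C^*$-algebras.
\end{enumerate}
\end{corollary}

\begin{remark}
The closest earlier results known to us are the following.
\begin{enumerate}
\item Many algebras have been realized as Calkin algebras. Kania and Laustsen~\cite{kl}, whose paper prompted this work, obtained the upper triangular $(2\times2)$-matrices and all finite-dimensional semisimple complex algebras. Motakis~\cite{mo} obtained $C(K)$ for every compact metric space $K$. Liu and Shen~\cite{ls} obtained bounded inverse limits of finite-dimensional algebras, including $\ell_\infty$.
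\item Horv\'ath and Kania~\cite{hk} showed by counting that some $C^*$-algebras of density continuum are not Calkin algebras of separable spaces. Acuaviva and Acuaviva~\cite{aa} constructed unital Banach algebras which are not Calkin algebras at all.
\item Boedihardjo~\cite{bo} embedded every separable unital subalgebra of $\Q(\ell_2)$ into $\Q(\ell_p)$ for $1<p<\infty$. Thus the presence in $\Q(X)$ of such a subalgebra cannot force $X$ to contain~$\ell_2$.
\end{enumerate}
We are not aware of a previous theorem which identifies an infinite-dimensional space among all separable Banach spaces from its Calkin algebra.
\end{remark}

We do not know whether separability can be omitted from Theorem~\ref{main}, or whether $\ell_2$ can be replaced with $\ell_p$. Our last result restricts the possible non-separable exceptions.

\begin{proposition}\label{nonsep}
Suppose that $X$ is non-separable and that $\Q(X)$ is as in Theorem~\ref{general}. Then every operator on $X$ with separable range is compact, and countably many functionals separate the points of $X$. In particular, Theorems~\ref{main} and~\ref{general} also hold for all reflexive spaces, all weakly compactly generated spaces and all spaces containing~$c_0$.
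\end{proposition}

In Section~\ref{sec2} we expand the identity on $X$ as an unconditional series of compact operators. Section~\ref{sec3} describes which sequences of compact operators can be summed. With this description we construct, in Section~\ref{sec4}, a sequence of vectors whose subsequences can be mapped to each other by uniformly bounded operators. Section~\ref{sec5} converts this homogeneity into an upper $\ell_2$-estimate.

\section{An unconditional expansion of the identity operator}\label{sec2}
\subsection*{Conventions}
Until the end of the proof of Theorem~\ref{general}, $X$ satisfies its hypotheses, $\A$ is the $C^*$-algebra in question, and $\pi\colon\B(X)\to\A$ is a surjective homomorphism with kernel $\K(X)$. By Johnson's theorem on epimorphisms onto semisimple Banach algebras, $\pi$ is bounded. Fix $\gamma\ge\max\{1,\|\pi\|\}$ such that each $a\in\A$ has a lift of norm at most $\gamma\|a\|$. We use two facts about $\A$. The first is standard (see \cite[Section~4.1]{ro}), and the second is a special case of saturation.
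\begin{itemize}
\item[(A1)] There are isometries $s_0,s_1,\ldots\in\A$ with orthogonal ranges. For each $a\ne0$ there are $b,c\in\A$ with $bac=1$ and $\|b\|\,\|c\|\le2/\|a\|$.
\item[(A2)] Consider countably many equations $b_nxc_n=a_n$, together with a condition $\|x\|\le r$ or $\|x\|=r$. If every finite subsystem has a solution $x\in\A$, then so does the whole system.
\end{itemize}

A sequence $(K_m)$ in a Banach space is \emph{$\lambda$-wuC} if $\|\sum\alpha_mK_m\|\le\lambda\max|\alpha_m|$ for all finitely supported scalar sequences, and \emph{wuC} if this holds for some $\lambda$. We use the theorems of Bessaga and Pe\l czy\'nski that wuC series converge unconditionally in spaces not containing $c_0$, and that $X$ contains a complemented copy of $\ell_1$ if $X^*$ contains $c_0$; see~\cite{lt}.

\begin{lemma}\label{noc0}
Neither $X$ nor $X^*$ contains $c_0$.
\end{lemma}

\begin{proof}
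Otherwise, using Sobczyk's theorem in the first case, $X$ contains a complemented copy of $c_0$ or $\ell_1$. Let $F$ be $\ell_\infty^n$ or $\ell_1^n$, respectively. Repeating an operator down the diagonal gives an injective homomorphism $\theta\colon\B(F)\to\A$ whose norm is bounded independently of~$n$.

Represent $\A$ faithfully on a Hilbert space. Take $x_0\in F$ and $f_0\in F^*$ of norm one with $f_0(x_0)=1$, and a unit vector $\xi$ fixed by $\theta(x_0\otimes f_0)$. Since $\theta(x_0\otimes f)\theta(x\otimes f_0)\xi=f(x)\xi$, the map $x\mapsto\theta(x\otimes f_0)\xi$ embeds $F$ in Hilbert space with distortion at most $\|\theta\|^2$. This is impossible for large~$n$.
\end{proof}

Consequently, if $(K_m)$ is wuC in $\B(X)$, then $\sum K_m$ and $\sum K_m^*$ converge unconditionally in the strong operator topology. Hence, for each compact operator $L$,
\begin{equation}\label{tails}
\Bigl\|L\sum_{m\in E}K_m\Bigr\|+\Bigl\|\sum_{m\in E}K_mL\Bigr\|\to0\quad\text{as}\quad\min E\to\infty.
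\end{equation}

\subsection*{Averaging}
Measurability and integrals of operator-valued functions refer to the strong operator topology, in which the closed balls of $\B(X)$ are Polish. Take increasing finite-dimensional subspaces $X_k$ with dense union, and set
\[ d_k(T)=\sup_{\|x\|\le1}\dist(Tx,X_k),\qquad d(T)=\lim_kd_k(T). \]
These are Borel seminorms on each ball, and $d$ is the Hausdorff measure of non-compactness. Thus $d$ vanishes on $\K(X)$, $d(I)=1$ and $d(ATB)\le\|A\|d(T)\|B\|$. By (A1),
\begin{equation}\label{dequiv}
\gamma^{-1}d(T)\le\|\pi T\|\le2\gamma^2d(T).
\end{equation}
For a bounded measurable function $F$ on a probability space we have $d_k(\int F)\le\int d_k(F)$. Dominated convergence therefore gives
\begin{equation}\label{integral}
\Bigl\|\pi\Bigl(\int F\Bigr)\Bigr\|\le2\gamma^3c\quad\text{whenever}\quad\|\pi F(\omega)\|\le c\ \text{almost everywhere}.
\end{equation}
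The case $c=0$ is the strong convex compactness property of $\K(X)$; see Voigt~\cite{vo}.

Let $\Omega=\{\pm1\}^\N$ with its Haar measure. For bounded Borel functions $F,G\colon\Omega\to\B(X)$ and $B\subseteq\N$, define
\[ \langle F,G\rangle_B=\iint F(\omega)\,G(\omega|_B\cup\omega'|_{\N\setminus B})\,d\omega\,d\omega'. \]

\begin{lemma}\label{multiplier}
Let $B_1,\ldots,B_R$ partition $\N$. For $S\subseteq\{1,\ldots,R\}$, let $B_S=\bigcup_{i\in S}B_i$ and let $c_S$ be a real number. Then
\[ \Bigl\|\pi\Bigl(\sum_Sc_S\langle F,G\rangle_{B_S}\Bigr)\Bigr\|\le2\gamma^5\|F\|_\infty\|G\|_\infty\max_{S'}\Bigl|\sum_{S\supseteq S'}c_S\Bigr|. \]
\end{lemma}

\begin{proof}
Take independent random points $\omega^1,\ldots,\omega^M$ of $\Omega$. For $u\in\{1,\ldots,M\}^R$, let $\omega^u$ agree with $\omega^{u_i}$ on $B_i$ for each $i$. On $L_2(\{1,\ldots,M\}^R)$, let $Q_S$ be the conditional expectation onto the coordinates in $S$, and set $Q=\sum c_SQ_S$. Splitting each factor into the constants and their orthogonal complement, we see that $Q$ is self-adjoint with eigenvalues among the numbers $\sum_{S\supseteq S'}c_S$.

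Let $Z_S$ be the mean of $F(\omega^u)G(\omega^v)$ over the pairs $(u,v)$ which agree on $S$. Then $\pi(\sum c_SZ_S)$ is the product of the row $(M^{-R/2}\pi F(\omega^u))_u$, the scalar matrix $Q$ and the column $(M^{-R/2}\pi G(\omega^v))_v$. Its norm is thus at most $\gamma^2\|F\|_\infty\|G\|_\infty\|Q\|$.

If $u$ and $v$ agree exactly on $S$, then $F(\omega^u)G(\omega^v)$ has expectation $\langle F,G\rangle_{B_S}$. The other pairs in $Z_S$ form a proportion at most $R/M$. Now apply \eqref{integral} and let $M\to\infty$.
\end{proof}

Set $p_n=s_ns_n^*$ and fix lifts $P_n$. The obstacle in the next proof is that a measurable choice of lifts need not depend linearly on its parameter, even modulo the compact operators. We extract its linear part by means of the noise operators, which play a related role in Pisier's work on $K$-convexity~\cite{pi2}.

\begin{lemma}\label{lifting}
There are $m_1<m_2<\cdots$ and a wuC sequence $(A_i)$ in $\B(X)$ such that $\pi(A_i)p_{m_j}=\delta_{ij}p_{m_j}$ for all $i,j$.
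\end{lemma}

\begin{proof}
By (A2), for each $\omega\in\Omega$ there is an operator $T$ of norm at most $\gamma$ such that $d(TP_n-\omega_nP_n)=0$ for all $n\in\N$. This is a Borel relation. By the Jankov--von Neumann selection theorem \cite[Theorem~18.1]{ke} and the measurability of analytic sets, there is a bounded Borel function $T\colon\Omega\to\B(X)$ which satisfies it almost everywhere. Set $E_m=\int\omega_mT(\omega)\,d\omega$. By \eqref{integral}, $\pi(E_m)p_n=\delta_{mn}p_n$.

Write $T^\alpha(\omega)=T(\alpha\omega)$. For a function $F$ on $\Omega$, write $\partial_mF(\alpha)=F(\alpha)-F(\alpha')$, where $\alpha'$ is $\alpha$ with its $m^{\text{th}}$ sign reversed. Define
\[ \Lambda_j(\alpha)=2^j\,\mathbb E\bigl(\langle T,T^\alpha\rangle_B-\langle T,T^\alpha\rangle_\emptyset\bigr)\qquad(j\ge0,\ \alpha\in\Omega), \]
where the random set $B$ contains each integer independently with probability $2^{-j}$. We claim that, for a constant $C$,
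\begin{equation}\label{Lambda}
\|\pi(\Lambda_{j+1}(\alpha)-\Lambda_j(\alpha))\|\le C2^{-j},\qquad
\|\pi(\partial_m\Lambda_j(\alpha)-2\alpha_mE_m^2)\|\le C2^{-j}.
\end{equation}

For the first estimate, distribute the integers independently and uniformly among $R=2^{j+1}$ sets $B_i$. Then $\Lambda_{j+1}(\alpha)-\Lambda_j(\alpha)=\mathbb E\sum c_S\langle T,T^\alpha\rangle_{B_S}$, where $c_S$ equals $-R/2$, $1$ and $-1/(R-1)$ for $|S|=0,1,2$, respectively, and vanishes otherwise. Each sum $\sum_{S\supseteq S'}c_S$ is $0$ or $-1/(R-1)$, so Lemma~\ref{multiplier} and \eqref{integral} apply.

For the second, set $G=\partial_m(T^\alpha)$. Then $\langle T,G\rangle_B=0$ unless $m\in B$, and $\langle T,G\rangle_{\{m\}}=2\alpha_mE_m^2$. Distributing $\N\setminus\{m\}$ among $R=2^j$ sets, we obtain
\[ \partial_m\Lambda_j(\alpha)-2\alpha_mE_m^2=\mathbb E\Bigl(\frac1R\sum_{i=1}^R\langle T,G\rangle_{B_i\cup\{m\}}-\langle T,G\rangle_{\{m\}}\Bigr). \]
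For the partition $\{m\},B_1,\ldots,B_R$ the relevant sums are $0$ or $1/R$. This proves \eqref{Lambda}.

Thus $\pi\Lambda_j(\alpha)$ converges uniformly to a bounded function of $\alpha$. By \eqref{dequiv}, an operator $Y$ lifts the limit if and only if $d(Y-\Lambda_j(\alpha))\to0$, which is again a Borel relation. A second selection gives a bounded Borel function $Y$ on $\Omega$ such that
\[ K_m(\omega):=\partial_mY(\omega)-2\omega_mE_m^2 \]
is compact for all $m$ and almost all $\omega$. The bounded function $\Theta(\alpha)=\int T(\alpha\omega)Y(\omega)\,d\omega$ satisfies
\[ \partial_m\Theta(\alpha)=2\alpha_mE_m^3+\int T(\alpha\omega)K_m(\omega)\,d\omega. \]
The last integral is compact by \eqref{integral}. It is also norm-continuous in $\alpha$. Indeed,
\[ \|(T(\alpha\omega)-T(\beta\omega))K_m(\omega)\|\le2\|K_m\|_\infty\bigl\|(T(\alpha\omega)-T(\beta\omega))|_{X_k}\bigr\|+2\|T\|_\infty d_k(K_m(\omega)). \]
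The integral of the second term tends to $0$ as $k\to\infty$, and translation is continuous on $L_1(\Omega;\B(X_k,X))$.

Let $\mathbf1=(1,1,\ldots)$. Choose $m_1<m_2<\cdots$ such that $\|\partial_{m_i}\Theta(\alpha)-\partial_{m_i}\Theta(\mathbf1)\|\le2^{-i}$ whenever $\alpha_n=1$ for all $n<m_{i+1}$. Set $A_i=\frac12\partial_{m_i}\Theta(\mathbf1)$, so that $\pi A_i=\pi(E_{m_i})^3$. Given a finite set $F$, start from $\mathbf1$ and reverse the coordinates $m_i$, $i\in F$, one at a time in decreasing order. Telescoping gives $\|\sum_{i\in F}A_i\|\le\|\Theta\|_\infty+1$. Hence $(A_i)$ is wuC.
\end{proof}

\begin{proposition}\label{expansion}
There is a wuC sequence $(D_n)$ in $\K(X)$ whose strong sum is $I$. The space $X$ is reflexive, and $\K(X)$ is separable.
\end{proposition}

\begin{proof}
Assume first that every wuC sequence in $\K(X)$ has a compact sum. Let $A=\sum A_i$ with $(A_i)$ as in Lemma~\ref{lifting}. Then $\sum_{i\ne j}A_iP_{m_j}$ is compact, so $\pi(A)p_{m_j}=p_{m_j}$. Any finitely many of the conditions
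\[ \|q\|=1,\qquad(1-\pi A)q=0,\qquad\pi(A_i)q=0\quad(i\in\N) \]
are satisfied by some $p_{m_j}$. By (A2) they have a common solution, with lift $Q$, say. Then $(A_iQ)$ is wuC in $\K(X)$ and its sum $AQ$ is not compact, a contradiction.

So some wuC sequence in $\K(X)$ has a non-compact sum. By (A1) we obtain $(D_n)$ by multiplying it on both sides by fixed operators and adjoining one compact term.

For $x^{**}\in X^{**}$, the series $\sum D_n^{**}x^{**}$ is wuC in $X$, so it converges to some $x\in X$. Since $\sum D_n^*f=f$ in norm for each $f\in X^*$, we have $x^{**}=x$. Thus $X$ is reflexive. Hence $X^*$ is separable, and so is $\K(X)$.
\end{proof}

\section{Summing sequences of compact operators}\label{sec3}
\noindent
Fix $\kappa\ge1$ such that $(D_n)$ is $\kappa$-wuC, and write $D_E=\sum_{n\in E}D_n$ and $R_n=D_{[1,n]}$. A \emph{window} is an operator $D_E$ with $E$ a finite interval; it is \emph{beyond} $n$ if $\min E>n$. A sequence of windows is \emph{successive} if its intervals are, in which case it is $\kappa$-wuC. Windows need not be projections.

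We say that a sequence $(K_m)$ in $\K(X)$ is \emph{separated} by the successive windows $W_m=D_{I_m}$ if, for each $m$, the operators
\[ D_EK_m,\ K_mD_E\quad(E\cap I_m=\emptyset),\qquad W_mK_l,\ K_lW_m,\ W_mW_l,\ W_lW_m\quad(l<m) \]
have norm at most $4^{-m}$. Every wuC sequence in $\K(X)$ has a separated subsequence: use \eqref{tails} to choose in turn $\min I_m$, the $m^{\text{th}}$ term and $\max I_m$. In this recursion, we may also take each term from a prescribed member of a countable family of wuC sequences.

\begin{lemma}\label{rules}
Let $(K_m)$ be $\lambda$-wuC in $\K(X)$, with sum $K$.
\begin{enumerate}
\item If $(K_m')$ is $\mu$-wuC and $T\in\B(X)$, then $(K_mTK_m')$ is $\lambda\mu\|T\|$-wuC.
\item Suppose that $(K_m)$ is separated by $(W_m)$. Then $W_mK-K_m\to0$ and $KW_m-K_m\to0$ in norm. Moreover, $\limsup\|K_m\|\le\gamma\kappa^2\|\pi K\|$, and some subsequence is $(\gamma\kappa^2\|\pi K\|+1)$-wuC.
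\item For any sets $E_m\subseteq\N$, the sequence $(D_{E_m}K_m)$ has a $(\kappa\lambda+1)$-wuC subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). The sum $\sum\alpha_mK_mTK_m'$ is the average of $(\sum\omega_m\alpha_mK_m)T(\sum\omega_mK_m')$ over all choices of signs.

(ii). The first assertion is immediate from the definition. If $T$ lifts $\pi K$ with $\|T\|\le\gamma\|\pi K\|$, it implies that $W_mTW_m-K_m\to0$. Now use (i).

(iii). Along a separated subsequence, $\|D_{E_m}K_m-D_{E_m\cap I_m}K_m\|\le4^{-m}$. Use (i) again.
\end{proof}

\begin{lemma}\label{gluing}
There is a constant $C_0$ such that, given countably many $1$-wuC sequences in $\K(X)$, some $C_0$-wuC sequence in $\K(X)$ shares a subsequence with each of them.
\end{lemma}

\begin{proof}
Take $\iota\colon\N\to\N$ with all fibres infinite. Choose $(K_m)$, separated by $(W_m)$, such that $(K_m)_{\iota(m)=i}$ is a subsequence of the $i^{\text{th}}$ given sequence. Set
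\[ a_i=\pi\Bigl(\sum_{\iota(m)=i}K_m\Bigr),\qquad h_i=\pi\Bigl(\sum_{\iota(m)=i}W_m\Bigr). \]
Separation gives $a_ih_j=h_ja_i=\delta_{ij}a_i$. Averaging over signs, we see that $\sum_{i\le n}h_ih_i^*$ and $\sum_{i\le n}h_i^*h_i$ have norm at most $(\gamma\kappa)^2$. Hence $\sum_{i\le n}a_i=\sum_{i\le n}h_ia_ih_i$ has norm at most $\gamma^3\kappa^2$.

By (A2) there is $T$ with $\|T\|\le\gamma^4\kappa^2$ and $\pi(T)h_i=a_i$ for all $i$. Multiplying on the right by $W_m$, we find that $TW_m^2-K_m\to0$ along each fibre of $\iota$. The sequence $(TW_m^2)$ is $\gamma^4\kappa^4$-wuC. Retain infinitely many indices in each fibre, with total error at most~$1$.
\end{proof}

We next replace this condition on sequences with a condition on individual operators. The statement is modelled on Todor\v cevi\'c's theorem that the orthogonal of an analytic $P$-ideal is countably generated~\cite{to}.

\begin{proposition}\label{gauge}
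There are a constant $C_1$ and subsets $\G_1\supseteq\G_2\supseteq\cdots$ of the unit ball of $\K(X)$ such that, for each $\lambda>0$:
\begin{enumerate}
\item every $\lambda$-wuC sequence in $\K(X)$ lies eventually in each set $\lambda\G_k$;
\item if $K_m\in\lambda\G_{k_m}$ and $k_m\to\infty$, then $(K_m)$ has a $C_1\lambda$-wuC subsequence.
\end{enumerate}
\end{proposition}

\begin{proof}
We may take $\lambda=1$. Let $\mathscr D$ be a countable dense subset of $\K(X)$. Call a finite sequence $F$ in $\mathscr D$ \emph{good} if, for every countable family of $2$-wuC sequences in $\K(X)$, some $2C_0$-wuC sequence begins with $F$ and shares a subsequence with each member of the family. The empty sequence is good by Lemma~\ref{gluing}. For good $F$ and $n\in\N$, set
\[ \G(F,n)=\{K:\|K-K'\|<2^{-n}\text{ for some }K'\in\mathscr D\text{ such that }(F,K')\text{ is good}\}. \]

Every $1$-wuC sequence lies eventually in $\G(F,n)$. Otherwise some such sequence $(K_m)$ avoids this set. Take $K_m'\in\mathscr D$ with $\|K_m-K_m'\|<2^{-n-m}$. For each $m$, a countable family witnesses that $(F,K_m')$ is not good. Apply the goodness of $F$ to the union of these families together with the $2$-wuC sequence $(K_m')$. The resulting sequence contains some $K_m'$ after $F$. Moving this term next to $F$ contradicts the choice of the $m^{\text{th}}$ family.

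Enumerate the sets $\G(F,n)$, and let $\G_k$ be the intersection of the first $k$ with the unit ball of $\K(X)$. Then (i) holds. In (ii), we can recursively choose $m_n$ and $K_n'\in\mathscr D$ such that $\|K_{m_n}-K_n'\|<2^{-n}$ and $(K_1',\ldots,K_n')$ is good. Thus $C_1=2C_0+1$ will do.
\end{proof}

\section{The construction of a homogeneous sequence}\label{sec4}
\noindent
The aim of this section is the following result.

\begin{proposition}\label{homogeneous}
There are a constant $C_2$ and a semi-normalized, weakly null sequence $(z_n)$ in $X$ with the following property. Whenever $n_m,n_m'\to\infty$, there is, after passing to a subsequence, a $C_2$-wuC sequence $(K_m)$ in $\K(X)$ such that $K_mz_{n_m}-z_{n_m'}\to0$.
\end{proposition}

Choose lifts $J_i$ of $s_i$ and $L_i$ of $s_i^*$ for $i=0,1,2$ such that $L_iJ_j=\delta_{ij}I$. To see that this is possible, let $J\colon X^3\to X$ and $L\colon X\to X^3$ be formed from arbitrary lifts. As $LJ-I$ is compact, $J$ has finite-dimensional kernel and complemented range. The range has infinite codimension because $s_3^*s_i=0$ for $i<3$. After a finite-rank perturbation, $J$ therefore has a left inverse $L'$, and we replace $L$ with $L+(I-LJ)L'$. The formula
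\[ \phi(T)=J_0TL_0+J_1TL_1 \]
defines an endomorphism of $\B(X)$ such that $\|\pi\phi(T)\|\le\|\pi T\|$.

Our first lemma factors the fourth power of a window through an arbitrarily remote part of $X$.

\begin{lemma}\label{move}
There is $\mu\ge1$ such that, for all $k\in\N$ and $\epsilon>0$, some $n$ has the following property. For every window $H$ beyond $n$, every $N\in\N$ and every $\eta>0$, there are $U,V\in\mu\G_k$ with $\|VU-H^4\|<\epsilon$ and $\|R_NU\|<\eta$.
\end{lemma}

\begin{proof}
The constants $\mu_0$ and $\mu$ below, and those implicit in the $O$-notation, depend only on $\gamma$, $\kappa$, $C_1$, $\|J_i\|$ and $\|L_i\|$. Suppose that the assertion fails for $k$ and $\epsilon$. Take successive windows $H_m$ and numbers $N_m,\eta_m$ which witness this. By \eqref{tails}, choose $N_m'$ such that
\begin{equation}\label{remote}
\|R_{N_m}J_iD_E\|\le\eta_m/m\qquad(i=0,1,2,\ E\subseteq(N_m',\infty)).
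\end{equation}

Fix $j\in\N$. Say that a finite set $F\subseteq\N$ \emph{serves} $m$ if there are operators $A_m,B_m$ of norm at most $\mu_0$ and a set $E_m\subseteq(N_m',\infty)$ such that
\[ V_m=H_mA_m,\qquad U_m=D_FB_mH_m,\qquad U_m'=D_{E_m}B_mH_m \]
belong to $\mu_0\G_j$ and $\|H_m^2-V_m(U_m+U_m')\|<1/j$. We claim that, for a suitable $\mu_0$, some $F$ serves infinitely many $m$.

If not, choose recursively $m_1<m_2<\cdots$ and successive windows $D_{I_l}$ beyond $N_{m_l}'$, of norm at least $1/2$, such that no subset of $I_1\cup\cdots\cup I_{l-1}$ serves $m_l$. Such windows exist because $\|I-R_n\|\ge1$ for all $n$. By Lemma~\ref{rules}(ii), we may pass to a subsequence so that $E=\bigcup I_l$ satisfies $\|\pi D_E\|\ge1/(2\gamma\kappa^2)$. By (A1), $AD_EB-I$ is compact for some $A,B$ whose norms are bounded in terms of $\gamma$ and $\kappa$. With $F_l=I_1\cup\cdots\cup I_{l-1}$, we obtain
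\[ H_{m_l}^2-H_{m_l}A\,\bigl(D_{F_l}BH_{m_l}+D_{E\setminus F_l}BH_{m_l}\bigr)\to0. \]
By Lemma~\ref{rules}(iii), the sequences $(H_{m_l}A)$, $(D_{F_l}BH_{m_l})$ and $(D_{E\setminus F_l}BH_{m_l})$ are $\mu_0$-wuC along a common subsequence, for a suitable $\mu_0\ge\|A\|,\|B\|$. Proposition~\ref{gauge}(i) now shows that $F_l$ serves $m_l$ for some $l$. This contradiction proves the claim.

Take such an $F$. As $D_F$ is compact, so is the map $Z\mapsto D_FZD_F$ on $\B(X)$ (Vala's theorem). Hence $F$ serves two indices $m'>m\ge j$ such that $H_{m'}$ is beyond $N_m'$ and
\[ \|D_F(B_mH_m^2A_m-B_{m'}H_{m'}^2A_{m'})D_F\|<1/j. \]
Set $P=V_mU_m$ and $P'=V_mU_m'$. Then
\[ P^2=(V_mU_{m'})(V_{m'}U_m)+O(1/j),\qquad H_m^4=P^2+PP'+P'H_m^2+O(1/j). \]
Consequently the operators
\begin{align*}
U^{(j)}&=J_0V_{m'}U_m+J_1U_m'+J_2U_m'H_m^2,\\
V^{(j)}&=V_mU_{m'}L_0+PV_mL_1+V_mL_2
\end{align*}
satisfy $V^{(j)}U^{(j)}=H_m^4+O(1/j)$. By \eqref{remote}, $\|R_{N_m}U^{(j)}\|=O(\eta_m/j)$.

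Now let $j$ vary. By Proposition~\ref{gauge}(ii) and Lemma~\ref{rules}(i), both $(U^{(j)})$ and $(V^{(j)})$ are $\mu$-wuC along a subsequence, for a suitable $\mu$. So they both lie in $\mu\G_k$ for arbitrarily large $j$. This contradicts the choice of $H_m$, $N_m$ and $\eta_m$.
\end{proof}

Iterating Lemma~\ref{move} directly would lose a constant factor at each step. The next lemma prevents this by a splitting of the kind used in real interpolation.

\begin{lemma}\label{improve}
There are constants $\lambda\ge\kappa^2$, $\lambda'$ and $\beta$ such that, for all $k,i\in\N$, the following hold for all sufficiently large $k'$.
\begin{enumerate}
\item Let $u,v\in\lambda\G_{k'}$ and $U,V\in\mu\G_{k'}$, and suppose that $\|VvuU-H^4\|<1/k'$ for some window $H$ beyond $k'$. Then there are $u',v'\in\lambda\G_k$ and an operator $Y$ with $\|Y\|\le\beta$ such that
\[ u'=\phi(uU)Y\qquad\text{and}\qquad v'u'=VvuU. \]
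\item $\phi^i(\lambda\G_{k'})\subseteq\lambda'\G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Consider a sequence of data $u_m,v_m,U_m,V_m,H_m$ satisfying the hypotheses with $k'\to\infty$. It suffices to obtain the conclusion for some $m$. Set $w_m=u_mU_m$, $w_m'=V_mv_m$, $K_m=w_m'w_m$ and $M=C_1^2\lambda\mu$. After passing to a subsequence, $(w_m)$ and $(w_m')$ are $M$-wuC, $(K_m)$ is $(\kappa^4+1)$-wuC, and $(w_m)$ is separated by windows $(W_m)$.

Let $a=\pi(\sum w_m)$ and $c=a^*(1+aa^*)^{-1}$. Both $c$ and $a-aca=(1+aa^*)^{-1}a$ are contractions. Lift them to $T$ and $T'$ of norm at most $\gamma$. Lemma~\ref{rules}(ii) gives
\[ w_m-w_mTw_m-W_mT'W_m\to0, \]
so we may suppose that $(w_m-w_mTw_m)$ is $(\gamma\kappa^2+1)$-wuC. Define
\begin{align*}
Y_m&=M^{1/2}J_0(I-Tw_m)+M^{-1/2}J_1,\\
u_m'&=\phi(w_m)Y_m=M^{1/2}J_0(w_m-w_mTw_m)+M^{-1/2}J_1w_m,\\
v_m'&=M^{-1/2}w_m'L_0+M^{1/2}K_mTL_1.
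\end{align*}
Then $v_m'u_m'=K_m$, and both $(u_m')$ and $(v_m')$ are $CM^{1/2}$-wuC, where $C$ depends only on $\gamma$, $\kappa$ and the norms of $J_0,J_1,L_0,L_1$. Fix $\lambda\ge\kappa^2$ so large that $CC_1(\lambda\mu)^{1/2}\le\lambda$. Then $u_m',v_m'\in\lambda\G_k$ eventually. The formula for $Y_m$ gives a bound $\beta$ independent of $k$ and of the data.

(ii). Let $K_m\in\lambda\G_{k_m}$ with $k_m\to\infty$. After passing to a subsequence, $(K_m)$ is $C_1\lambda$-wuC and $(\phi^i(K_m))$ is separated. Since $\|\pi\phi^i(\sum K_m)\|\le\gamma C_1\lambda$, Lemma~\ref{rules}(ii) gives a $\lambda'$-wuC subsequence of $(\phi^i(K_m))$, where $\lambda'=\gamma^2\kappa^2C_1\lambda+1$. So $\phi^i(K_m)\in\lambda'\G_i$ for some $m$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{homogeneous}]
Choose $1=k_1<k_2<\cdots$ such that Lemma~\ref{improve} holds for $k=k_i$, $i$ and $k'=k_{i+1}$. Set $\beta_1=\beta$ and $\beta_{i+1}=\|\phi\|^i\beta\mu\beta_i$. Take $\epsilon_i>0$ such that
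\[ \epsilon_i<\min\{1/4,1/k_{i+1}\},\qquad\mu(\mu+1)\epsilon_{i+1}\le\epsilon_i/2,\qquad\|\phi\|^i\beta_i(\mu+1)\epsilon_{i+1}\le1/i. \]
Let $N_i\ge k_{i+1}$ be the integer given by Lemma~\ref{move} for $k_{i+1}$ and $\epsilon_i/2$. By Proposition~\ref{gauge}(i), we may also suppose that $H^2\in\lambda\G_{k_i}$ for every window $H$ beyond $N_i$.

As $R_{N_1}$ is compact, there is a unit vector $x$ with $R_{N_1}x$ as small as we wish. We can therefore choose $x$ and a window $H_1$ beyond $N_1$ with $\|H_1^4x\|\ge3/4$. Given $H_i$ beyond $N_i$, apply Lemma~\ref{move} with $N=N_{i+1}$ and a small $\eta$, and set $H_{i+1}=R_{N'}-R_{N_{i+1}}$ for a large $N'$. This gives $U_i,V_i\in\mu\G_{k_{i+1}}$ such that
\[ \|V_iU_i-H_i^4\|\le\epsilon_i/2,\qquad\|H_{i+1}^4U_i-U_i\|\le\epsilon_{i+1}. \]

Fix $n$. By downward induction on $i\le n$ we define $u_{i,n},v_{i,n}\in\lambda\G_{k_i}$ with $\|v_{i,n}u_{i,n}-H_i^4\|\le\epsilon_i$. Begin with $u_{n,n}=v_{n,n}=H_n^2$. Given the pair with index $i+1$, we have
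\begin{equation}\label{return}
\|v_{i+1,n}u_{i+1,n}U_i-U_i\|\le(\mu+1)\epsilon_{i+1},
\end{equation}
and so $\|V_iv_{i+1,n}u_{i+1,n}U_i-H_i^4\|\le\epsilon_i$. Lemma~\ref{improve}(i) supplies the next pair, with $u_{i,n}=\phi(u_{i+1,n}U_i)Y_{i,n}$ and $\|Y_{i,n}\|\le\beta$.

Set $z_n=u_{1,n}x$. Since $\|v_{1,n}z_n\|\ge1/2$, we have $1/(2\lambda)\le\|z_n\|\le\lambda$. As $\phi$ is multiplicative, repeated substitution gives, for $i<n$,
\[ z_n=\phi^i(u_{i+1,n})y_{i,n},\quad\text{where}\quad y_{i,n}=\phi^i(U_i)Z_{i,n}x\quad\text{and}\quad\|Z_{i,n}\|\le\beta_i. \]
Here $Z_{1,n}=Y_{1,n}$ and $Z_{i+1,n}=\phi^i(Y_{i+1,n}U_i)Z_{i,n}$. By \eqref{return},
\[ \|\phi^i(v_{i+1,n})z_n-y_{i,n}\|\le1/i. \]

The operator $\phi^i(U_i)$ is compact and independent of $n$. We may therefore restrict $n$ to an infinite set along which $(y_{i,n})_n$ converges for every $i$. For fixed $i$ and all large $n,n'$ in this set,
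\[ \|\phi^i(u_{i+1,n'})\phi^i(v_{i+1,n})z_n-z_{n'}\|\le2\lambda'/i, \]
and both operators in this product belong to $\lambda'\G_i$. Given $n_m,n_m'\to\infty$, let $i=i_m\to\infty$ sufficiently slowly, and let $K_m$ be the product. Proposition~\ref{gauge}(ii) and Lemma~\ref{rules}(i) give the required property, with $C_2=(C_1\lambda')^2$.

Finally, $K_m^*f\to0$ for each $f\in X^*$ along the wuC subsequence. Thus every subsequence of $(z_n)$ has a weakly null subsequence, and $(z_n)$ is weakly null.
\end{proof}

\section{Upper $\ell_2$-estimates: the proofs of Theorems~\ref{main} and~\ref{general}}\label{sec5}
\noindent
We require a $C^*$-algebraic form of Maurey's empirical method~\cite{pi1}. The point is that $r$ does not depend on $n$.

\begin{lemma}\label{maurey}
For all $\rho,\epsilon>0$ there is $r\in\N$ with the following property. Let $\psi\in\A^*$ and $g_0,\ldots,g_n\in\A$ have norm at most $\rho$. Let $y=\sum_{j=0}^n\nu_j^{1/2}a_jg_j$, where $(\nu_j)$ is a probability vector and $\sum a_ja_j^*\le1$. Then there are indices $j_1,\ldots,j_r$ and elements $b_1,\ldots,b_r\in y\A$ such that
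\[ \sum_{l=1}^rb_lb_l^*\le1\qquad\text{and}\qquad\Bigl|\psi\Bigl(y-r^{-1/2}\sum_{l=1}^rb_lg_{j_l}\Bigr)\Bigr|<\epsilon. \]
\end{lemma}

\begin{proof}
In a suitable $*$-representation there is a unit vector $\xi$ with $|\psi(a)|\le\rho\|a\xi\|$ for all $a$. Choose the $j_l$ independently with distribution $(\nu_j)$, and set
\[ g=\sum_j\nu_jg_j^*g_j,\qquad h=\frac1r\sum_lg_{j_l}^*g_{j_l}. \]
Take $\delta>0$ with $\rho\sqrt\delta<\epsilon/2$. Since $y^*y\le g$, the element $c=y(g+\delta)^{-1/2}$ is a contraction. The elements $b_l=r^{-1/2}c(h+\delta)^{-1/2}g_{j_l}^*$ satisfy $\sum b_lb_l^*\le1$ and $r^{-1/2}\sum b_lg_{j_l}=c(h+\delta)^{-1/2}h$. The error is therefore at most
\[ \rho\bigl\|\bigl((g+\delta)^{1/2}-(h+\delta)^{1/2}\bigr)\xi\bigr\|+\rho\sqrt\delta. \]
Independence gives $\mathbb E\|(h-g)\zeta\|^2\le\rho^4\|\zeta\|^2/r$ for each fixed vector $\zeta$. From $h^p-g^p=\sum_{i<p}h^{p-1-i}(h-g)g^i$ we obtain $\mathbb E\|(h^p-g^p)\xi\|\le p\rho^{2p}/\sqrt r$. Approximating $(t+\delta)^{1/2}$ on $[0,\rho^2]$ by a polynomial, we see that the expected error is less than $\epsilon$ for some $r$ depending only on $\rho$ and $\epsilon$.
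\end{proof}

Recall that a sequence $(x_n)$ is \emph{weakly $2$-summable} if $\sup_{\|f\|\le1}\sum|f(x_n)|^2<\infty$, that is, if it is the image of the unit vector basis of $\ell_2$ under a bounded operator.

\begin{proposition}\label{upper}
The space $X$ contains a semi-normalized, weakly $2$-summable sequence.
\end{proposition}

\begin{proof}
\emph{Step 1: a tree of vectors.} Let $\mathscr T$ be the tree of finite sequences of positive integers, ordered by extension, and write $uk$ for the $k^{\text{th}}$ child of $u$. Fix a bijection $\#\colon\mathscr T\to\N$; we write $t\to\infty$ if $\#t\to\infty$. For $u=(k_1,\ldots,k_d)$, set $s_u=s_{k_1}\cdots s_{k_d}$, with $s_\emptyset=1$, and
\[ e_u=s_us_u^*,\qquad c_u=s_us_0s_0^*s_u^*. \]
Then $c_u,e_{u1},e_{u2},\ldots$ are orthogonal subprojections of $e_u$. Fix lifts $\tilde e_u$ and $\tilde c_u$, and a lift $S_u$ of $s_us_0$ with $\|S_u\|\le\gamma$.

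Let $(z_n)$ be as in Proposition~\ref{homogeneous}. As it is weakly null, there are windows $W_n$, whose intervals move off to infinity, such that $W_nz_n-z_n\to0$. For $t=uk$ set $x_t=S_uz_{n(t)}$. Here $n(t)\ge\#t$ is so large that $\|x_t\|\ge\|z_{n(t)}\|/(2\gamma)$, that $S_uW_{n(t)}\in\gamma\kappa\G_{\#t}$, and that
\begin{equation}\label{corners}
\|\tilde c_ux_t-x_t\|\le1/\#t,\qquad\|\tilde e_vx_t-x_t\|\le1/\#t\quad(v<t).
\end{equation}
This is possible by Proposition~\ref{gauge}(i) and because compact operators map $(z_n)$ to null sequences.

There is a constant $\rho\ge\gamma\sup\|z_n\|$ with the following property.
\begin{itemize}
\item[$(*)$] If $t_m\to\infty$ and $n_m\to\infty$, then there is $G\in\B(X)$ with $\|\pi G\|\le\rho$ such that $Gz_{n_m}-x_{t_m}\to0$ along a subsequence.
\end{itemize}
Indeed, apply Proposition~\ref{homogeneous} with $n_m'=n(t_m)$, and compose with the operators $S_uW_{n(t)}$ belonging to $t=t_m$. Along a subsequence we obtain a $\gamma\kappa C_1C_2$-wuC sequence $(K_m)$ in $\K(X)$ with $K_mz_{n_m}-x_{t_m}\to0$. Along a further subsequence, $\|K_lz_{n_m}\|\le4^{-\max\{l,m\}}$ for $l\ne m$, and we take $G=\sum K_m$. In particular, $x_t\to0$ weakly as $t\to\infty$.

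\smallskip
\emph{Step 2: the inductive statement.} For $t\in\mathscr T$, $f\in X^*$ and $d\ge0$, set
\[ q_d(t,f)=\Bigl(\sum_{v\le t,\ |v|>d}|f(x_v)|^2\Bigr)^{1/2}. \]
Call $t$ \emph{terminal} if it is minimal with the property that $q_0(t,f_t)>\rho^2+2$ for some $f_t$ in the unit ball of $X^*$. Fix such an $f_t$, and write $q_d(t)=q_d(t,f_t)$. An infinite branch containing no terminal node yields the required sequence. Assume that there is none. Then the tree $\mathscr T_0$ of nodes which do not properly extend a terminal node is well-founded.

Let $r_d$ be given by Lemma~\ref{maurey} for $\rho$ and $2^{-d-1}$. We prove the following by well-founded induction on $u\in\mathscr T_0$, where $d=|u|$.
\begin{itemize}
\item[$(**)$] There are $a_1,\ldots,a_{r_d}\in e_u\A e_u$ with $\sum a_ja_j^*\le1$, terminal nodes $t_m\ge u$, and nodes $t_{m,j}>u$ with $t_{m,j}\to\infty$ as $m\to\infty$, such that
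\[ \limsup_m\Bigl(q_d(t_m)-r_d^{-1/2}\sum_{j=1}^{r_d}\real f_{t_m}(A_jx_{t_{m,j}})\Bigr)<2^{-d}. \]
\end{itemize}
Here $A_j$ is a lift of $a_j$; its choice is immaterial because the vectors are weakly null. For a terminal $u$, take $a_j=0$, $t_m=u$ and $t_{m,j}=um$.

\smallskip
\emph{Step 3: the inductive step.} Let $u\in\mathscr T_0$ be non-terminal, and set $n=r_{d+1}$. Suppose that $(**)$ holds for each child $uk$, with coefficients $a_1^k,\ldots,a_n^k$. Since the projections $e_{uk}$ are orthogonal, each element $\sum_{j\le n}\sum_{k\le N}a_j^ks_j^*$ is a contraction. By (A2) there is a contraction $a$ with
\[ (e_u-c_u)a=a,\qquad as_je_{uk}=a_j^k\quad(1\le j\le n,\ k\in\N). \]
Set $a_j=as_j$, with lifts $A_j$. Then $\sum_{j=1}^na_ja_j^*\le e_u-c_u$.

For each $k$, take a sufficiently late term of the sequence associated with $uk$. By \eqref{corners}, this gives a terminal node $t_k\ge uk$ and nodes $t_{k,j}>uk$ such that
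\[ q_{d+1}(t_k)\le n^{-1/2}\sum_{j=1}^n\real f_{t_k}(A_jx_{t_{k,j}})+2^{-d-1}. \]
Set $t_{k,0}=uk$. There are $\theta_k\in[0,1]$ and unimodular scalars $\zeta_k$ such that
\[ q_d(t_k)=\theta_k^{1/2}\real\bigl(\zeta_kf_{t_k}(x_{t_{k,0}})\bigr)+(1-\theta_k)^{1/2}q_{d+1}(t_k). \]

Pass to a subsequence along which $\theta_k\to\theta$ and $\zeta_k\to\zeta$. Since $t_{k,j}\to\infty$, by $(*)$ we may also suppose that $G_jz_k-x_{t_{k,j}}\to0$ for $0\le j\le n$, where $g_j=\pi G_j$ has norm at most $\rho$. Let $\mathscr U$ be a free ultrafilter on this subsequence. The formula
\[ \psi(\pi T)=\lim_{\mathscr U}f_{t_k}(Tz_k) \]
defines a functional on $\A$ of norm at most $\rho$. Set $a_0=\zeta c_u$, $\nu_0=\theta$ and $\nu_j=(1-\theta)/n$ for $j\ge1$. Then $\sum_{j=0}^na_ja_j^*\le e_u$. Combining the estimates above with \eqref{corners}, we obtain
\[ \lim_{\mathscr U}q_d(t_k)\le\real\psi\Bigl(\sum_{j=0}^n\nu_j^{1/2}a_jg_j\Bigr)+2^{-d-1}. \]
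Lemma~\ref{maurey} gives indices $j_l$ and elements $b_l\in e_u\A$, with $\sum_{l=1}^{r_d}b_lb_l^*\le1$ and lifts $B_l$, such that
\[ \lim_{\mathscr U}\Bigl(q_d(t_k)-r_d^{-1/2}\sum_{l=1}^{r_d}\real f_{t_k}(B_lx_{t_{k,j_l}})\Bigr)<2^{-d}. \]
By \eqref{corners} we may replace $b_l$ with $b_le_u$. Passing to a subsequence, we obtain $(**)$ for $u$.

\smallskip
\emph{Step 4: the root.} Apply $(**)$ to $u=\emptyset$. Pass to a subsequence and form $g_j$ and $\psi$ from $(*)$ as in Step~3. Then
\[ \rho^2+2\le\lim_{\mathscr U}q_0(t_m)<r_0^{-1/2}\Bigl|\psi\Bigl(\sum_{j=1}^{r_0}a_jg_j\Bigr)\Bigr|+1\le\rho^2+1, \]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
By Proposition~\ref{expansion}, $X^*$ is separable and $\Q(X^*)$ is isomorphic to the opposite algebra of $\A$, which satisfies the same hypotheses. Proposition~\ref{upper} therefore gives semi-normalized, weakly $2$-summable sequences $(x_n)$ in $X$ and $(f_n)$ in $X^*$. Passing to a subsequence, we may suppose that $(x_n)$ is basic, with bounded biorthogonal functionals $x_n^*\in X^*$.

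The operator $Tx=\sum f_n(x)x_n$ factors through $\ell_2$. It is not compact, because $T^*x_n^*=f_n$ is semi-normalized and weakly null. By (A1), some compact perturbation of $I$ factors through $\ell_2$. Hence a closed subspace of finite codimension in $X$ embeds in $\ell_2$, and $X$ is isomorphic to $\ell_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Isomorphic spaces have isomorphic Calkin algebras. For complex scalars the converse is a case of Theorem~\ref{general}. For real scalars, note that the Calkin algebra of the complexification of $X$ is the complexification of $\Q(X)$. The complexification of $X$ is therefore Hilbertian, and so is $X$.
\end{proof}

\section{Other algebras and larger spaces: the proofs of Corollary~\ref{cor} and Proposition~\ref{nonsep}}

\begin{proof}[Proof of Corollary~\ref{cor}]
All the algebras listed are countably degree-$1$ saturated \cite{fh}. They are purely infinite and simple, by a theorem of Lin~\cite{lin} in case (i) and by the norm estimate in (A1) in case (ii). If one of them is the Calkin algebra of a separable space, then it is isomorphic to $\Q(\ell_2)$ by Theorem~\ref{general}. It is then $*$-isomorphic to $\Q(\ell_2)$ by Gardner's theorem~\cite{ga}. This proves (i). It also proves (ii), because ultrapowers are countably quantifier-free saturated, whereas $\Q(\ell_2)$ is not~\cite{fh}.
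\end{proof}

\begin{proof}[Proof of Proposition~\ref{nonsep}]
The operators with separable range form a proper ideal containing $\K(X)$. As $\Q(X)$ is simple, they are all compact.

Suppose that no countable set of functionals separates the points of $X$. We annihilate countably many compact errors, an idea taken from~\cite{aa}. Let $S_n$ and $S_n'$ lift $s_n$ and $s_n^*$, with norms at most $\gamma$. For each finitely supported sequence $\alpha$ in $\mathbb Q+\mathrm i\mathbb Q$, choose compact operators $K_\alpha,K_\alpha'$ such that
\[ \Bigl\|\sum\alpha_nS_n-K_\alpha\Bigr\|\le\gamma\|\alpha\|_2,\qquad\Bigl\|\sum\alpha_nS_n'-K_\alpha'\Bigr\|\le\gamma\|\alpha\|_2. \]
These operators and the operators $S_n'S_n-I$ have separable ranges, and so do their adjoints. Hence they all vanish at some $x\ne0$, and their adjoints all vanish at some $f\ne0$. The sequences $(S_nx)$ and $(f\circ S_n')$ are then semi-normalized and weakly $2$-summable. As in the proof of Theorem~\ref{general}, they give a non-compact operator on $X$ which factors through $\ell_2$. This contradicts the first paragraph.

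Finally, each infinite-dimensional space in the classes listed has a non-compact operator with separable range. For weakly compactly generated spaces this follows from the Amir--Lindenstrauss theorem, and for spaces containing $c_0$ from the Josefson--Nissenzweig theorem.
\end{proof}

\end{document}
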